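\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,bm,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Steady flows on a prescribed isovortical surface]
{Smooth steady Euler flows on a prescribed isovortical surface in a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A two-dimensional ideal fluid moves on an isovortical surface, the orbit of its vorticity under area-preserving diffeomorphisms. Arnold's stability theorems start from a smooth critical point of the energy on such a surface. We prove that these critical points exist for a single vortex in any smooth bounded domain with positive boundary curvature: if a smooth positive vorticity is constant on the boundary and has just one critical point, which is nondegenerate, then its isovortical surface contains a smooth steady flow. No smallness or symmetry is assumed, and the result is false without convexity. When the critical point is a minimum, the steady flow is unique and Lyapunov stable. The proof rests on a balance law along the isobars, which shows that no new stagnation point can appear along a family of steady flows with positive vorticity.
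\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{Sec1}

The vorticity of a two-dimensional ideal fluid is carried by an area-preserving flow, so the fluid never leaves the isovortical surface on which it starts. Steady flows are the critical points of the kinetic energy on these surfaces, and Arnold's two stability theorems \cite{A1,A2} single out flows that are strict minima or strict maxima. Both theorems are tests to be applied to a smooth steady flow that is already at hand. We are concerned with the question that comes before them: does a given isovortical surface contain a smooth steady flow at all? We answer it for a single vortex in a convex domain.

\subsection{2D Euler equations in a convex domain}

Let $D\subset\mathbb R^2$ be a bounded, simply connected domain of class $C^\infty$, with outward unit normal $\mathbf n$. \emph{Except in Example \ref{exa} and Section \ref{Sec2}, the curvature $\kappa$ of $\partial D$ is assumed to be positive.} Denote by $\mathsf G$ the inverse of $-\Delta$ with zero boundary values. In terms of the vorticity $\omega$, the Euler equations read
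\begin{equation}\label{euler}
\partial_t\omega+\mathbf v\cdot\nabla\omega=0,\qquad
\mathbf v=(\partial_2\psi,-\partial_1\psi),\qquad \psi=\mathsf G\omega .
\end{equation}
They conserve the kinetic energy $E(\omega)=\frac12\int_D\omega\,\mathsf G\omega\,dx$. A smooth solution with initial value $\omega_0$ stays on the \emph{isovortical surface}
\[
\mathcal O_{\omega_0}:=\left\{\omega_0\circ\Phi\;\middle|\;\Phi\text{ is an area- and orientation-preserving $C^\infty$ diffeomorphism of }\bar D\right\}.
\]
This surface is contained in the \emph{rearrangement class} $\mathcal R_{\omega_0}$, the set of all measurable functions with the same distribution as $\omega_0$. It is much smaller than $\mathcal R_{\omega_0}$, since it also remembers the regularity of $\omega_0$ and the topology of its level curves.

A vorticity $\omega$ is \emph{steady} if $\mathbf v\cdot\nabla\omega=0$. This is the case when
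\begin{equation}\label{semi}
-\Delta\psi=g(\psi)\ \text{ in }D,\qquad \psi=0\ \text{ on }\partial D .
\end{equation}
Arnold's first theorem states that such a flow is Lyapunov stable in the $L^2$ norm of the vorticity if $g'<0$ on the range of $\psi$. His second theorem gives the same conclusion if $g'$ is positive and small enough.

\subsection{Arnold's variational principle}

Arnold proposed to find steady flows as extremals of $E$ on $\mathcal O_{\omega_0}$; see \cite[Chapter II]{AK}. The difficulty is that $\mathcal O_{\omega_0}$ is not closed in any topology in which $E$ gives compactness. We recall the work closest to ours.

\begin{itemize}
\item In plasma physics, Grad, Hu and Stevens \cite{GHS} introduced equilibrium equations whose right-hand side is prescribed in terms of the area enclosed by each level curve. Weak and variational formulations of such equations were studied by Temam \cite{Te} and by Laurence and Stredulinsky \cite{LS}, among others.

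\item Burton \cite{B87,B89,B05} replaced $\mathcal O_{\omega_0}$ by $\mathcal R_{\omega_0}$. For one-signed vorticity he obtained minimizers and maximizers, and he proved that strict extremals are stable. His extremals solve \eqref{semi} with a monotone $g$, but the method does not place them on $\mathcal O_{\omega_0}$. For vortex patches, the regularity, finiteness and stability of maximizers are studied in \cite{CWW}.

\item Ginzburg and Khesin \cite{GK} found isovortical surfaces that contain no steady flow. Izosimov and Khesin \cite{IK} characterized the surfaces that contain one for \emph{some} Riemannian metric.

\item Cabr\'e and Chanillo \cite{CC} proved the following. If $\kappa>0$, $g\ge0$ is smooth, and $\psi>0$ solves \eqref{semi} with $-\Delta-g'(\psi)\ge0$ on $H^1_0(D)$, then $\psi$ has exactly one critical point, and it is nondegenerate. Without the spectral assumption, the level sets of a positive solution in a convex domain need not be convex \cite{HNS}.

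\item Choffrut and \v Sver\'ak \cite{CS} showed that, near a nondegenerate flow without stagnation points in an annulus, steady flows are in one-to-one correspondence with isovortical surfaces. Further results on the local structure of the set of steady flows can be found in \cite{CDG,EH} and in the survey \cite{El}.

\item Wang, Wang and Zuo \cite{WWZ} showed that Arnold's second theorem holds whenever $0\le g'<\bm\Lambda_1$. In a simply connected domain their constant is given by
\begin{equation}\label{Lam}
\frac1{\bm\Lambda_1}=\sup\left\{\int_Df\,\mathsf Gf\,dx\;\middle|\;\int_Df\,dx=0,\ \|f\|_{L^2(D)}=1\right\}.
\end{equation}
It is strictly larger than the first Dirichlet eigenvalue.
\end{itemize}
To our knowledge, for a given domain without symmetry, smooth steady flows on a prescribed isovortical surface have so far been obtained only by perturbing a known steady flow.

\subsection{Main results}

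\begin{definition}
A function $u\in C^2(\bar D)$ is \emph{simple} if it is constant on $\partial D$ and has exactly one critical point in $\bar D$, which is nondegenerate. The other level sets of $u$ are then nested closed curves. We denote by $A_u(x)$ the area enclosed by the level curve through $x$, with $A_u=0$ at the critical point.
\end{definition}

If $\omega_0$ is smooth and simple, then $\omega_0=F\circ A_{\omega_0}$ for a smooth function $F$ on $[0,|D|]$, and this \emph{profile} determines $\mathcal O_{\omega_0}$; see Lemma \ref{chart}. We are thus led to the nonlocal problem
\begin{equation}\label{grad}
-\Delta\psi=F(A_\psi)\ \text{ in }D,\qquad \psi=0\ \text{ on }\partial D .
\end{equation}

\begin{theorem}[Existence]\label{thm1}
\begin{itemize}
\item[(i)] For every positive $F\in C^\infty([0,|D|])$, problem \eqref{grad} has a simple solution $\psi\in C^\infty(\bar D)$.
\item[(ii)] Let $\omega_0\in C^\infty(\bar D)$ be positive. Suppose that $\omega_0$ is simple or, more generally, constant on each level curve of some smooth simple function. Then $\mathcal O_{\omega_0}$ contains a steady vorticity, whose stream function is smooth and simple.
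\end{itemize}
\end{theorem}

The profile need not be monotone, and no bound is imposed on its size or its slope. If the critical point of a simple $\omega_0$ is a maximum, the flow has $g'>0$, as in Arnold's second theorem. If it is a minimum, we obtain a global form of the Choffrut--\v Sver\'ak correspondence, with a stagnation point.

\begin{theorem}[Uniqueness and stability]\label{thm2}
Let $\omega_0\in C^\infty(\bar D)$ be positive and simple, and suppose that its critical point is a minimum. Then $\mathcal O_{\omega_0}$ contains exactly one steady vorticity. It is the unique minimizer of $E$ on $\mathcal R_{\omega_0}$, it satisfies \eqref{semi} with $g'<0$, and it is Lyapunov stable in $L^2(D)$. Conversely, every smooth solution of \eqref{semi} with $g$ smooth, $g>0$ and $g'<0$ arises in this way.
\end{theorem}

Convexity cannot be dropped from these theorems.

\begin{example}[A surface without steady flows]\label{exa}
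Let $D$ be a smooth domain made of two equal disks joined by a thin neck. Then $\mathsf G1$ is larger at the two centers than anywhere on a cross-section of the neck. Take a smooth simple function $u$ on $\bar D$ and set $\omega_0=1+\varepsilon u$. If $\varepsilon>0$ is small, then for every $\omega\in\mathcal O_{\omega_0}$ the function $\mathsf G\omega$ is uniformly close to $\mathsf G1$, and hence has at least two local maxima. By Lemma \ref{equiv} below, no such $\omega$ is steady.
\end{example}

The estimate behind Theorem \ref{thm1} also shows that, in a convex domain, a vortex cannot split along a family of steady flows.

\begin{theorem}[Persistence of a single vortex]\label{thm3}
Let $\mathcal Z\subset C^2(\bar D)$ be connected. Suppose that each $\psi\in\mathcal Z$ solves \eqref{semi} for a smooth $g$, depending on $\psi$, such that
\[
\Lambda^{-1}\le g\le\Lambda,\qquad |g'|\le\Lambda\qquad\text{on the range of }\psi,
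\]
where $\Lambda$ is locally bounded on $\mathcal Z$. If one member of $\mathcal Z$ is simple, then all of them are.
\end{theorem}

There is no assumption on the Morse index here. For instance, the theorem applies to a branch of solutions of $-\Delta\psi=\lambda f(\psi)$, with $f>0$ and $\lambda>0$, that contains a semistable solution, and it remains valid past every turning point. It also gives the following description of the flows in Arnold's second theorem.

\begin{theorem}[Single vortex: $g'<\bm\Lambda_1$]\label{thm4}
Let $\psi\in C^2(\bar D)$ solve \eqref{semi}, where $g$ is smooth and satisfies $g>0$ and $0<g'<\bm\Lambda_1$ on the range of $\psi$. Then $\psi$ is simple.
\end{theorem}

\begin{remark}
Two questions are left open. When the critical point of $\omega_0$ is a maximum, we do not prove that the flow in Theorem \ref{thm1} is unique, or that it maximizes the energy; its stability follows from \cite{WWZ} if $g'<\bm\Lambda_1$. Also, Theorem \ref{thm3} says nothing about solutions of \eqref{semi} that cannot be connected to a simple one.
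\end{remark}

Theorem \ref{thm1} is proved by degree theory, and the main task is to show that a limit of simple solutions is simple. We use two known facts: the pressure obeys a maximum principle (see \cite{Sp}), and the direction of the velocity solves an elliptic equation (see \cite{HN}). The new ingredient is Proposition \ref{balance}. It attaches to each isobar a positive measure on the circle of directions whose barycenter is zero, as in Minkowski's closing condition for a convex curve. A new stagnation point would remove the mass from half of the circle, which is impossible. The center of the vortex needs a separate argument, because $g$ is a priori only H\"older continuous there. For smooth $g$, degenerate critical points were analyzed by Grossi \cite{Gr}.

Section \ref{Sec2} collects properties of simple functions. The balance law is derived in Section \ref{Sec3} and is used in Section \ref{Sec4} to prove a compactness theorem. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{Sec5}, and Theorems \ref{thm3} and \ref{thm4} in Section \ref{Sec6}.

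\section{Simple functions}\label{Sec2}

Convexity plays no role in this section. Let $B$ be the disk of area $|D|$ centered at the origin. The first lemma is a global form of the isochoric Morse lemma \cite{CV}.

\begin{lemma}\label{chart}
Let $u\in C^\infty(\bar D)$ be simple. There is an area- and orientation-preserving $C^\infty$ diffeomorphism $\Theta_u:\bar B\to\bar D$ such that $A_u(\Theta_u(y))=\pi|y|^2$. Every smooth function that is constant on the level curves of $u$ has the form $F\circ A_u$ with $F\in C^\infty([0,|D|])$. For $u$ itself, $F'$ does not vanish on $[0,|D|]$.
\end{lemma}

\begin{proof}
The Morse lemma and the flow of a gradient-like vector field give an orientation-preserving diffeomorphism $\Theta_0$ of a closed disk onto $\bar D$ with $u\circ\Theta_0=\mathrm{const}\pm|y|^2$. By Whitney's theorem on even functions, a smooth radial function is a smooth function of $|y|^2$. Applying this to the circular mean of the Jacobian of $\Theta_0$, we see that $A_u\circ\Theta_0$ is a smooth function of $|y|^2$ with positive derivative. A radial change of variables therefore yields a diffeomorphism $\Theta_1:\bar B\to\bar D$ with $A_u\circ\Theta_1=\pi|y|^2$.

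The Jacobian $j$ of $\Theta_1$ has mean one on each circle about the origin. Let $R_s$ be the rotation through the angle $s$, and put
\[
\chi(y)=\frac1{2\pi}\int_0^{2\pi}s\,\big(j(R_sy)-1\big)\,ds,\qquad j_t=1+t(j-1).
\]
Then $\chi$ is smooth and $\partial_\theta\chi=j-1$, where $\theta$ is the polar angle. The vector field $X_t=-(\chi/j_t)\partial_\theta$ satisfies $\partial_tj_t+\operatorname{div}(j_tX_t)=0$. Its time-one map $\Theta_2$ preserves the circles and pulls $j\,dy$ back to $dy$. Hence $\Theta_u=\Theta_1\circ\Theta_2$ has the required properties. The last two assertions follow from Whitney's theorem and the form of $u\circ\Theta_0$.
\end{proof}

\begin{lemma}\label{equiv}
Let $\omega_0=F\circ A_u$, where $u$ is smooth and simple and $F$ is smooth and positive. If $\psi$ is a smooth simple solution of \eqref{grad}, then $-\Delta\psi$ is steady and belongs to $\mathcal O_{\omega_0}$. Conversely, if $\omega_0$ is simple and $\omega\in\mathcal O_{\omega_0}$ is steady, then $\mathsf G\omega$ is a simple solution of \eqref{grad}.
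\end{lemma}

\begin{proof}
For the first assertion, note that $F\circ A_\psi=\omega_0\circ\Theta_u\circ\Theta_\psi^{-1}$ is constant along the streamlines.

For the second, $\omega$ is simple and $\omega=F\circ A_\omega$. By steadiness, $\psi=\mathsf G\omega$ is constant on the level curves of $\omega$, so $\psi=h\circ A_\omega$ with $h$ smooth. The divergence theorem gives
\[
-h'(a)\int_{\{A_\omega=a\}}|\nabla A_\omega|\,ds=\int_0^aF>0\qquad(0<a\le|D|).
\]
Thus $h'<0$ on $(0,|D|]$. Also $h'(0)<0$, since $\Delta\psi<0$ at the critical point of $\omega$. It follows that $\psi$ is simple and $A_\psi=A_\omega$.
\end{proof}

Set
\[
X:=\{u\in C^2(\bar D)\mid u|_{\partial D}=0\},\qquad
\mathcal U:=\{u\in X\mid u\text{ is simple and }u>0\text{ in }D\}.
\]
The set $\mathcal U$ is open in $X$. For $u\in\mathcal U$ let $a_u(t):=|\{u>t\}|$. Then
\begin{equation}\label{coarea}
A_u=a_u\circ u,\qquad -a_u'(t)=\int_{\{u=t\}}\frac{ds}{|\nabla u|}\quad(0<t<\max u).
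\end{equation}

\begin{lemma}\label{reg}
\begin{itemize}
\item[(i)] The map $u\mapsto A_u$ is continuous from $\mathcal U$ into $C(\bar D)$ and locally bounded from $\mathcal U$ into $C^{0,1}(\bar D)$.
\item[(ii)] If $u\in\mathcal U\cap C^{k,1/2}(\bar D)$ with $k\ge2$, then $A_u\in C^{k-1,1/2}(\bar D)$.
\item[(iii)] If $F$ is smooth, every solution $\psi\in\mathcal U$ of \eqref{grad} belongs to $C^\infty(\bar D)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A level curve at small distance $r$ from the critical point is convex and has length $O(r)$, and $|\nabla u|\ge cr$ on it. Hence $a_u'$ is bounded, locally uniformly in $u$. Continuity follows from the inequalities $a_u(u+2\varepsilon)\le A_w\le a_u(u-2\varepsilon)$, which hold when $\|u-w\|_{L^\infty}\le\varepsilon$.

(ii) Away from the critical point, the level curves are graphs of class $C^{k,1/2}$, jointly in the level and the parameter along the curve. So $A_u$ is of class $C^{k,1/2}$ there.

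Place the critical point at the origin, and let $u_*$ be the Taylor polynomial of $u$ of degree $k$. By Lemma \ref{chart}, applied inside a small level curve of $u_*$, the function $A_{u_*}$ is smooth near the origin. For small $r$ and $0\le\sigma\le1$, define
\[
w_\sigma(y)=r^{-2}\big(u_*(ry)-u(0)\big)+\sigma\phi(y),\qquad \phi(y)=r^{-2}(u-u_*)(ry).
\]
On any fixed ball, $\|\phi\|_{C^{k,1/2}}\le Cr^{k-2}$, and $w_\sigma$ tends in $C^{k,1/2}$ to a negative definite quadratic form as $r\to0$. We have
\[
\partial_\sigma A_{w_\sigma}(y)=\int_{\{w_\sigma=w_\sigma(y)\}}\frac{\phi-\phi(y)}{|\nabla w_\sigma|}\,ds .
\]
Writing the level curves as polar graphs, we see that the norm of this function in $C^{k-1,1/2}(\{1\le|y|\le4\})$ is at most $Cr^{k-2}$. Integration in $\sigma$ gives
\[
\|(A_u-A_{u_*})(r\,\cdot)\|_{C^{k-1,1/2}(\{1\le|y|\le4\})}\le Cr^k .
\]
Hence $A_u-A_{u_*}$ is of class $C^{k-1,1/2}$ near the origin.

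(iii) By (i) and Schauder theory, $\psi\in C^{2,1/2}(\bar D)$. By (ii), $\psi\in C^{k,1/2}(\bar D)$ implies $\psi\in C^{k+1,1/2}(\bar D)$.
\end{proof}

\section{A balance law along the isobars}\label{Sec3}

Let $\psi\in C^2(\bar D)$ solve \eqref{semi} with $g$ continuous and positive. Denote
\[
m=\max_{\bar D}\psi,\qquad G(t)=\int_0^tg,\qquad q=|\nabla\psi|,\qquad Q=\tfrac12q^2+G(\psi).
\]
The function $-Q$ is the pressure. Where $q>0$ we write
\[
-\nabla\psi=q\,\mathbf e,\qquad \mathbf e=(\cos\vartheta,\sin\vartheta),\qquad \mathbf t=J\mathbf e,
\]
where $J$ is the anticlockwise rotation through $\pi/2$. Then $\mathbf v=q\,\mathbf t$. By Hopf's lemma, $q>0$ and $\mathbf e=\mathbf n$ on $\partial D$.

\begin{lemma}\label{pressure}
We have
\begin{equation}\label{gradQ}
\nabla Q=(\nabla^2\psi-\Delta\psi\,I)\nabla\psi=\operatorname{div}(\mathbf v\otimes\mathbf v)\quad\text{in }D,
\end{equation}
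and
\begin{equation}\label{CR}
\nabla Q=q^2J\nabla\vartheta\quad\text{where }q>0 .
\end{equation}
In particular, $\operatorname{div}(q^{-2}\nabla Q)=0$ weakly in $\{q>0\}$, and $\partial_{\mathbf n}Q=-\kappa q^2<0$ on $\partial D$. If $\psi$ is simple, then $Q\le G(m)$.
\end{lemma}

\begin{proof}
Identity \eqref{gradQ} follows from $g(\psi)=-\Delta\psi$ and $(\mathbf v\cdot\nabla)\mathbf v=\nabla(q^2/2)+g(\psi)\nabla\psi$. Since $q\nabla\vartheta=-\nabla^2\psi\,\mathbf t$, both sides of \eqref{CR} are equal to
$q(\psi_{\mathbf{tt}}\,\mathbf e-\psi_{\mathbf{et}}\,\mathbf t)$. The equation for $Q$ follows, and so does the boundary condition, because $d\vartheta=\kappa\,ds$ on $\partial D$.

Let $\psi$ be simple. The boundary condition shows that $Q$ is not constant and has no maximum on $\partial D$. By the strong maximum principle, $Q$ attains its maximum at the critical point of $\psi$, where it equals $G(m)$.
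\end{proof}

Now suppose that $\psi$ and $g$ are smooth and that $\psi$ is simple. We call $\ell\in(0,G(m))$ \emph{admissible} if it is a regular value of both $Q$ and $Q|_{\partial D}$. By Sard's theorem, almost every $\ell$ is admissible. For such $\ell$, set
\[
\Omega=\{x\in D\mid Q(x)>\ell\},\qquad t_\ell=G^{-1}(\ell),\qquad
S(t)=\int_t^{t_\ell}\sqrt{2(\ell-G(\sigma))}\,d\sigma\quad(0\le t\le t_\ell).
\]
The boundary of $\Omega$ consists of the isobar $\Sigma=\{x\in D\mid Q(x)=\ell\}$ and a part $\Gamma$ of $\partial D$. Either of them may be empty. On $\partial\Omega$ we have $q>0$ and $\psi<t_\ell$. Define
\begin{equation}\label{rho}
\rho=S(\psi)\ \text{ on }\Sigma,\qquad \rho=S(0)+\frac{Q-\ell}{\kappa}\ \text{ on }\Gamma .
\end{equation}

\begin{proposition}\label{balance}
The angle $\vartheta$ maps $\partial\Omega$ bijectively onto $\mathbb R/2\pi\mathbb Z$, and it increases along the positive orientation. Regarded as a function of $\vartheta$, the positive density $\rho$ satisfies
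\begin{equation}\label{mink}
\int_0^{2\pi}\rho(\vartheta)\,(\cos\vartheta,\sin\vartheta)\,d\vartheta=0 .
\end{equation}
\end{proposition}

\begin{proof}
The set $\partial\Omega$ is a finite union of piecewise smooth closed curves, which we orient so that $\Omega$ lies on the left. On $\Sigma$ the unit tangent is $-J\nabla Q/|\nabla Q|$, so \eqref{CR} gives $d\vartheta=q^{-2}|\nabla Q|\,ds$. On $\Gamma$ we have $d\vartheta=\kappa\,ds$. Thus $\vartheta$ is strictly increasing, and each closed curve contributes a positive multiple of $2\pi$ to its total increment. The set $\Omega$ contains the only zero of $\nabla\psi$, which has index one. Hence the total increment is $2\pi$, and the first assertion follows.

By \eqref{gradQ}, the tensor $\mathbf v\otimes\mathbf v-(Q-\ell)I$ is divergence-free. If $\mathbf N$ is the outward normal of $\Omega$, then $\mathbf v\cdot\mathbf N\,ds=d\psi$ along $\partial\Omega$. Therefore
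\[
0=\int_\Sigma q\,\mathbf t\,d\psi-\int_\Gamma(Q-\ell)\,\mathbf e\,ds .
\]
On $\Sigma$ we have $q=\sqrt{2(\ell-G(\psi))}$, so that $q\,d\psi=-d(S(\psi))$. On $\Gamma$ the function $S(\psi)$ is constant. Integrating by parts around the closed curve $\partial\Omega$ and using $d\mathbf t=-\mathbf e\,d\vartheta$, we find
\[
\int_\Sigma q\,\mathbf t\,d\psi=-\int_{\partial\Omega}\mathbf t\,d(S(\psi))=-\int_{\partial\Omega}S(\psi)\,\mathbf e\,d\vartheta .
\]
Since $ds=d\vartheta/\kappa$ on $\Gamma$, this proves \eqref{mink}.
\end{proof}

We record three consequences of the definitions. If $g\ge\Lambda^{-1}$, then
\begin{equation}\label{Sbounds}
\rho\le m\,q\ \text{ on }\Sigma,\qquad \rho\ge c_\Lambda(t_\ell-\psi)^{3/2}\ \text{ on }\partial\Omega .
\end{equation}
Moreover, if $\zeta\in C^1(\bar D)$ vanishes near the critical point, then Stokes' theorem and \eqref{CR} give
\begin{equation}\label{stokes}
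\int_{\partial\Omega}\zeta\,d\vartheta=-\int_Dq^{-2}\,\nabla\zeta\cdot\nabla(Q-\ell)_+\,dx .
\end{equation}

\section{A compactness theorem}\label{Sec4}

For $\Lambda>1$, let $\mathcal K_\Lambda$ be the set of all $\psi\in\mathcal U$ that solve \eqref{grad} for some smooth $F$ with
\[
\Lambda^{-1}\le F\le\Lambda,\qquad |F'|\le\Lambda .
\]
By Lemmas \ref{chart} and \ref{reg}, each such $\psi$ is smooth and solves \eqref{semi} with the smooth function $g=F\circ a_\psi$. We do not yet have a bound on $g'$, since $a_\psi'$ involves $1/|\nabla\psi|$. This section is devoted to the following statement.

\begin{proposition}\label{compact}
The closure of $\mathcal K_\Lambda$ in $X$ is compact and is contained in $\mathcal U$.
\end{proposition}

Throughout the section, constants may depend on $D$ and $\Lambda$.

\begin{lemma}\label{apriori}
The set $\mathcal K_\Lambda$ is relatively compact in $X$. For every $\psi\in\mathcal K_\Lambda$,
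\begin{equation}\label{half}
0\le a_\psi(t)-a_\psi(t+h)\le C\sqrt h\qquad(t\ge0,\ h>0).
\end{equation}
\end{lemma}

\begin{proof}
The functions $\psi$ are bounded in $W^{2,4}(D)$, and $\psi\ge\Lambda^{-1}\mathsf G1$. Hence $q\ge c$ in a fixed neighborhood of $\partial D$. Let $\mu(\varepsilon)=|\{q<\varepsilon\}|$, and let $\chi$ be a smooth cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\varepsilon$ we can test the equation with $\chi(q/\varepsilon)$. This gives
\[
\Lambda^{-1}\mu(\varepsilon)\le C\int_{\{\varepsilon\le q<2\varepsilon\}}|\nabla^2\psi|\,dx\le C\big(\mu(2\varepsilon)-\mu(\varepsilon)\big)^{3/4}.
\]
It follows that $\mu(\varepsilon)^{-1/3}\ge\mu(2\varepsilon)^{-1/3}+c$, as one sees by distinguishing whether or not $\mu(\varepsilon)\le\mu(2\varepsilon)/2$. By iteration, $\mu(\varepsilon)\le C|\log\varepsilon|^{-3}$.

Testing the equation with $\min\{(\psi-t)_+,h\}$ gives $\int_{\{t<\psi\le t+h\}}q^2\,dx\le Ch$. For small $h$ we conclude that
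\[
a_\psi(t)-a_\psi(t+h)\le\mu(h^{1/4})+C\sqrt h\le C|\log h|^{-3}.
\]
Thus the functions $F(A_\psi)$ have a common Dini modulus of continuity. Near $\partial D$ they are uniformly Lipschitz, by \eqref{coarea} and the bound $q\ge c$. The interior estimate for the Poisson equation with Dini data \cite{Bu}, together with the boundary Schauder estimate \cite{GT}, shows that the Hessians $\nabla^2\psi$ are uniformly bounded and equicontinuous on $\bar D$. This proves the relative compactness.

Since $\Delta\psi\le-\Lambda^{-1}$, we can now cover $\bar D$ by a fixed finite family of squares with the following property: for each $\psi$ and each square, one of $\partial_{11}\psi$, $\partial_{22}\psi$ is at most $-1/(4\Lambda)$ throughout the part of $\bar D$ in that square. On every segment in the corresponding direction, the set $\{t<\psi\le t+h\}$ has length at most $C\sqrt h$. Fubini's theorem yields \eqref{half}.
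\end{proof}

Let now $\psi_n\in\mathcal K_\Lambda$ converge in $X$ to $\psi$. Quantities associated with $\psi_n$ carry the index $n$. After passing to a subsequence, $F_n$ and $a_{\psi_n}$ converge uniformly to functions $F$ and $a$. Here $a$ is nonincreasing, satisfies \eqref{half}, and vanishes on $[m,\infty)$. The limit $\psi$ solves \eqref{semi} with $g=F\circ a$, and
\begin{equation}\label{limit}
\Lambda^{-1}\le g\le\Lambda,\qquad |g(t)-g(t')|\le\Lambda|a(t)-a(t')|,\qquad Q\le G(m).
\end{equation}
For $0<t\le m$, the set $O_t=\{x\in D\mid\psi(x)<t\}$ is connected. Indeed, by the minimum principle each of its components reaches $\partial D$, and $O_t$ contains a collar of $\partial D$.

\begin{lemma}\label{nobirth}
Every critical point of $\psi$ is a global maximum point.
\end{lemma}

\begin{proof}
Let $t_0>0$ be the lowest critical value, attained at the critical point $x_0$, and suppose that $t_0<m$. If $x_0$ were nondegenerate, then for large $n$ the function $\psi_n$ would have a critical point near $x_0$ in addition to its maximum point. So $x_0$ is degenerate, and in suitable Cartesian coordinates
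\[
\nabla^2\psi(x_0)=\begin{pmatrix}0&0\\0&-g_0\end{pmatrix},\qquad g_0=g(t_0)>0 .
\]

\emph{Step 1: isobars with vanishing mass.} For large $n$ there are points $x_n\to x_0$ with $\partial_2\psi_n(x_n)=0$. They are not critical points of $\psi_n$, because $\psi_n(x_n)\to t_0<m$. After passing to a subsequence and rotating through $\pi$ if necessary, we have $\partial_1\psi_n(x_n)=-\varepsilon_n$ with $0<\varepsilon_n\to0$. Choose a level $\ell_n$ that is admissible for $\psi_n$ and satisfies $|\ell_n-Q_n(x_n)|\le\varepsilon_n^3$. Then $\ell_n\to G(t_0)$. By the $C^2$ convergence and \eqref{gradQ},
\begin{align*}
\varepsilon_n^{-1}\nabla\psi_n(x_n+\varepsilon_ny)&\to-(1,\,g_0y_2)&&\text{in }C_{\rm loc}(\mathbb R^2),\\
\varepsilon_n^{-2}\big(Q_n(x_n+\varepsilon_ny)-\ell_n\big)&\to-g_0y_1&&\text{in }C^1_{\rm loc}(\mathbb R^2).
\end{align*}
Hence, for each $K>0$, the isobar $\Sigma_n$ contains an arc that converges, in the variable $y$, to the segment $\{0\}\times[-K,K]$. On this arc $q_n\le C_K\varepsilon_n$, and $\vartheta_n$ runs through an interval that converges to $[-\arctan(g_0K),\arctan(g_0K)]$.

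By Proposition \ref{balance} and \eqref{Sbounds}, $\rho_n(\vartheta)\to0$ for every $\vartheta\in(-\pi/2,\pi/2)$. The densities $\rho_n$ are uniformly bounded, because $\kappa$ has a positive lower bound. So the first component of \eqref{mink} gives
\[
\int_0^{2\pi}\rho_n|\cos\vartheta|\,d\vartheta=2\int_{-\pi/2}^{\pi/2}\rho_n\cos\vartheta\,d\vartheta\to0 .
\]
Using the uniform bound once more, we obtain
\begin{equation}\label{vanish}
\int_0^{2\pi}\rho_n\,d\vartheta\to0 .
\end{equation}

\emph{Step 2: passage to the limit.} Let $\zeta\in C^1(\bar D)$ be supported in $\{x\in\bar D\mid\psi(x)<t_0\}$; it need not vanish on $\partial D$. On its support, $q_n$ and $t_{\ell_n}-\psi_n$ are bounded below by positive constants for large $n$. By \eqref{Sbounds} and \eqref{vanish}, the left-hand side of \eqref{stokes} tends to zero. The functions $(Q_n-\ell_n)_+$ are uniformly Lipschitz and converge uniformly to $w:=(Q-G(t_0))_+$. Therefore
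\begin{equation}\label{neumann}
\int_Dq^{-2}\,\nabla\zeta\cdot\nabla w\,dx=0 .
\end{equation}
In particular, $w$ is a nonnegative solution of a locally uniformly elliptic equation in the connected set $O_{t_0}$. By Harnack's inequality, either $w>0$ or $w\equiv0$ in $O_{t_0}$.

In the first case, $\nabla w=\nabla Q$ in $O_{t_0}$. Take $\zeta=1$ near $\partial D$. By Lemma \ref{pressure}, the integral in \eqref{neumann} equals $-\int_{\partial D}\kappa\,ds=-2\pi$, a contradiction.

In the second case, take a disk in the nonempty open set $\{\psi>t_0\}$ whose boundary touches $\{\psi=t_0\}$ at a point $z$. Since $\psi$ is superharmonic, Hopf's lemma gives $q(z)>0$. Then $z\in\overline{O_{t_0}}$ and $w(z)=q(z)^2/2>0$, again a contradiction.
\end{proof}

\begin{lemma}\label{nondeg}
Every global maximum point of $\psi$ is nondegenerate.
\end{lemma}

\begin{proof}
Suppose that the origin is a degenerate maximum point. We may assume that the only nonzero entry of $\nabla^2\psi(0)$ is $\partial_{22}\psi(0)=-g_0$, where now $g_0=g(m)$. We compare $\psi$ with the shear flow $U(x_2)$ defined for small $|x_2|$ by
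\[
\int_{U(x_2)}^m\frac{d\sigma}{\sqrt{2(G(m)-G(\sigma))}}=|x_2| .
\]
It is of class $C^2$ and satisfies $-U''=g(U)$, $U(0)=m$ and $\frac12U'^2+G(U)=G(m)$. Set
\[
v=\psi-U,\qquad \eta(r)=\sup_{0<|x|\le r}\frac{|v(x)|}{|x|^2}.
\]
The function $\eta$ is nondecreasing, and $\eta(r)\to0$ as $r\to0$. Note that
\begin{equation}\label{Qv}
Q-G(m)=U'\partial_2v+\tfrac12|\nabla v|^2+G(\psi)-G(U).
\end{equation}
We shall show that $\eta$ is bounded below by a power of $r$, and also that it decays faster than every power.

\emph{Step 1: a lower bound.} By Lemmas \ref{pressure} and \ref{nobirth}, the nonnegative function $G(m)-Q$ solves $\operatorname{div}(q^{-2}\nabla\,\cdot)=0$ in the connected set $O_m$. It is not identically zero, since $\partial_{\mathbf n}Q<0$ on $\partial D$. Hence it is positive in $O_m$.

For small $r$, the speed $q$ is comparable to $r$ in the disk of radius $3r/4$ centered at $(0,r)$. Harnack's inequality in these disks, iterated over dyadic values of $r$, gives
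\[
G(m)-Q(0,r)\ge cr^{N_0}
\]
for some $N_0$. On the other hand, $|v|\le4r^2\eta(2r)$ in $B_{2r}(0)$ and $\nabla^2v$ is bounded. By interpolation, $|\nabla v(0,r)|\le Cr\sqrt{\eta(2r)}$. So \eqref{Qv} yields $G(m)-Q(0,r)\le C\sqrt{\eta(2r)}$. Consequently there is an $N$ such that
\begin{equation}\label{lower}
\eta(r)\ge r^N\qquad\text{for all small }r .
\end{equation}

\emph{Step 2: $v$ is almost harmonic.} Let $f=-\Delta v=g(\psi)-g(U)$. Fix a small $r$, let $0<s\le r$, and put $\delta=s^2\eta(r)$. In $B_s(0)$ we have $|v|\le\delta$, so \eqref{limit} gives
\[
|f|\le\Lambda\big(a(U-\delta)-a(U+\delta)\big).
\]
Since $|U'(x_2)|$ is comparable to $|x_2|$, the set $\{x_2\mid|U(x_2)-t|\le\delta\}$ has length at most $C\delta(m-t+\delta)^{-1/2}$ for $t\le m$. By \eqref{half}, $a(m-h)\le C\sqrt h$. Fubini's theorem and a dyadic decomposition in $m-t$ therefore give
\[
\int\big(a(U-\delta)-a(U+\delta)\big)\,dx_2\le C\delta\int\frac{|da(t)|}{\sqrt{m-t+\delta}}\le C\delta\log\frac1\delta .
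\]
By \eqref{lower}, $\log(1/\delta)\le C\log(1/s)\le Cs^{-1/2}$. Hence, for every disk $B'$ of radius $d$,
\begin{equation}\label{morrey}
\int_{B'\cap B_s(0)}|f|\,dx\le C\,d\,s^{3/2}\,\eta(r)\qquad(0<s\le r).
\end{equation}
Identify $\mathbb R^2$ with $\mathbb C$, and define
\[
R(x)=-\frac1{2\pi}\int_{B_r(0)}\left(\log\Big|1-\frac xy\Big|+\operatorname{Re}\Big(\frac xy+\frac{x^2}{2y^2}\Big)\right)f(y)\,dy .
\]
The expression in brackets is bounded in absolute value by $C|x|^3/|y|^3$ if $|y|\ge2|x|$, and by $C|x|^2/|y|^2+\big|\log(|x-y|/|x|)\big|$ if $|y|\le2|x|$. Summing \eqref{morrey} over dyadic annuli around $0$ and around $x$, we obtain
\[
|R(x)|\le C\,\eta(r)\,|x|^{5/2}\qquad\text{in }B_r(0).
\]
The kernel differs from the Newtonian kernel by a harmonic polynomial in $x$. So $v-R$ is harmonic in $B_r(0)$, and it is $o(|x|^2)$ at the origin.

\emph{Step 3: blow-up.} Let $v_r(x)=v(rx)/(r^2\eta(r))$ for $x\in B_1(0)$. Then $|v_r|\le1$. By Step 2, $v_r$ lies within $C\sqrt r$ of a harmonic function that vanishes at the origin together with its first and second derivatives. Thus every sequence $r\to0$ has a subsequence along which $v_r$ converges locally uniformly to a harmonic function $H$ with the same vanishing property.

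By \eqref{limit} and \eqref{Qv},
\[
\frac{U'(rx_2)}r\,\partial_2v_r+(g_0+o(1))\,v_r\le0 .
\]
Since $U'(rx_2)/r\to-g_0x_2$ in $C^1$, we may pass to the limit in the sense of distributions. This gives
\[
x_2\,\partial_2H-H\ge0\qquad\text{in }B_1(0).
\]
For a harmonic function $H$, the mean of the left-hand side over the circle $|x|=s$ is $\frac12s^2\partial_{22}H(0)-H(0)$, which is zero here. Hence $x_2\partial_2H=H$. Differentiating in $x_2$ gives $\partial_{22}H=0$, and then $\partial_{11}H=0$. So $H$ is a polynomial of degree at most two, and therefore $H=0$.

It follows that $v_r\to0$ uniformly on $\{|x|\le1/2\}$ as $r\to0$. Taking $r=2|x|$, we obtain $|v(x)|\le o(1)|x|^2\eta(2|x|)$ as $x\to0$. This means that $\eta(r/2)=o(\eta(r))$, which contradicts \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
Compactness is contained in Lemma \ref{apriori}. Let $\psi$ be the limit of a sequence $\psi_n\in\mathcal K_\Lambda$. By Lemmas \ref{nobirth} and \ref{nondeg}, all its critical points are nondegenerate maximum points. For large $n$, each of them is close to a critical point of $\psi_n$. Since $\psi_n$ has only one, so does $\psi$. Thus $\psi\in\mathcal U$.
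\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{Sec5}

\subsection{Proof of Theorem \ref{thm1}}

For $0\le\tau\le1$, set $F_\tau=1-\tau+\tau F$ and define
\[
T_\tau:\mathcal U\to X,\qquad T_\tau u=\mathsf G\big(F_\tau(A_u)\big).
\]
By Lemma \ref{reg}(i) and Schauder theory, each point of $\mathcal U$ has a neighborhood that is mapped into a bounded subset of $C^{2,1/2}(\bar D)$, uniformly in $\tau$. Moreover, $(\tau,u)\mapsto T_\tau u$ is continuous.

Let $\mathcal F$ be the set of all $u\in\mathcal U$ such that $u=T_\tau u$ for some $\tau\in[0,1]$. There is a $\Lambda$ such that $\mathcal F\subset\mathcal K_\Lambda$. By Proposition \ref{compact} and continuity, $\mathcal F$ is a compact subset of $\mathcal U$. Covering it by finitely many small balls, we obtain a bounded open set $\mathcal V$ with
\[
\mathcal F\subset\mathcal V\subset\overline{\mathcal V}\subset\mathcal U
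\]
such that $T$ is a compact map on $[0,1]\times\overline{\mathcal V}$. There are no fixed points on $\partial\mathcal V$, so the Leray--Schauder degree $\deg(I-T_\tau,\mathcal V,0)$ does not depend on $\tau$.

The map $T_0$ is constant, with value $\mathsf G1$. By the theorem of Cabr\'e and Chanillo recalled in Section \ref{Sec1}, $\mathsf G1$ belongs to $\mathcal U$, and hence to $\mathcal V$. Thus the degree is one, and $T_1$ has a fixed point $\psi\in\mathcal U$. It is smooth by Lemma \ref{reg}(iii). This proves (i).

In the situation of (ii), Lemma \ref{chart} gives $\omega_0=F\circ A_u$ with $u$ smooth and simple and $F$ smooth and positive. The assertion follows from (i) and Lemma \ref{equiv}. \qed

\subsection{Proof of Theorem \ref{thm2}}

By Lemma \ref{chart}, $\omega_0=F\circ A_{\omega_0}$ with $F'>0$ on $[0,|D|]$. By Theorem \ref{thm1}, there is a steady vorticity in $\mathcal O_{\omega_0}$. Let $\omega^s$ be any such vorticity, and let $\psi^s=\mathsf G\omega^s$. Lemmas \ref{chart} and \ref{equiv} show that $\omega^s=g(\psi^s)$, where $g=F\circ a_{\psi^s}$ is smooth and $g'<0$ on the range of $\psi^s$. So $\omega^s$ is stable, by Arnold's first theorem \cite{A1,A2}.

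Let $\omega\in\mathcal R_{\omega_0}$ with $\omega\ne\omega^s$. Since $\omega^s$ is a decreasing function of $\psi^s$, the Hardy--Littlewood inequality gives $\int_D\psi^s(\omega-\omega^s)\,dx\ge0$. Hence
\[
E(\omega)-E(\omega^s)=\int_D\psi^s(\omega-\omega^s)\,dx+E(\omega-\omega^s)>0 .
\]
Thus $\omega^s$ is the unique minimizer of $E$ on $\mathcal R_{\omega_0}$. In particular, it is the only steady vorticity in $\mathcal O_{\omega_0}$.

Conversely, let $\psi$ solve \eqref{semi} with $g>0$ and $g'<0$. Then $\psi$ is simple, by the theorem of Cabr\'e and Chanillo. So $g(\psi)$ is a positive simple function whose critical point is a minimum. \qed

\section{Proofs of Theorems \ref{thm3} and \ref{thm4}}\label{Sec6}

\subsection{Proof of Theorem \ref{thm3}}

The set $\mathcal Z\cap\mathcal U$ is open in $\mathcal Z$, so it suffices to show that it is also closed. Let $\psi\in\mathcal Z\cap\mathcal U$. Then $\psi$ is smooth and solves \eqref{grad} with the smooth profile $F=g\circ a_\psi^{-1}$. Let $L(t)$ be the length of $\{\psi=t\}$. By \eqref{coarea}, the Cauchy--Schwarz inequality and the isoperimetric inequality,
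\[
-a_\psi'(t)\ge\frac{L(t)^2}{\int_{\{\psi=t\}}q\,ds}
\ge\frac{4\pi a_\psi(t)}{\int_{\{\psi>t\}}g(\psi)\,dx}\ge\frac{4\pi}\Lambda .
\]
Hence $|F'|\le\Lambda^2/(4\pi)$. A sequence in $\mathcal Z\cap\mathcal U$ that converges in $\mathcal Z$ therefore lies in some $\mathcal K_{\Lambda'}$. By Proposition \ref{compact}, its limit belongs to $\mathcal U$. \qed

\subsection{Proof of Theorem \ref{thm4}}

Modify $g$ outside the range of $\psi$ so that it is smooth on $\mathbb R$, lies between two positive constants, and satisfies $0\le g'\le L<\bm\Lambda_1$. Let $\bar\omega$ be the mean of $g(\psi)$ over $D$. Then $\inf g<\bar\omega<\sup g$.

For $u\in L^2(D)$ set $\mathcal Nu=g(u+c)$, where the constant $c$ is chosen so that $\mathcal Nu$ has mean $\bar\omega$. Since $|g(s)-g(s')|^2\le L\,(g(s)-g(s'))(s-s')$, we have
\[
\|\mathcal Nu_1-\mathcal Nu_2\|_{L^2}^2\le L\int_D(\mathcal Nu_1-\mathcal Nu_2)(u_1-u_2)\,dx .
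\]
In particular, $\mathcal Nu$ does not depend on the choice of $c$. If $\omega_1$ and $\omega_2$ have mean $\bar\omega$, then \eqref{Lam} and the Cauchy--Schwarz inequality for the positive form $\int_Df_1\mathsf Gf_2\,dx$ give
\[
\|\mathcal N\mathsf G\omega_1-\mathcal N\mathsf G\omega_2\|_{L^2}\le\frac L{\bm\Lambda_1}\|\omega_1-\omega_2\|_{L^2}.
\]
So, for $0\le\tau\le1$, the map $\omega\mapsto(1-\tau)\bar\omega+\tau\mathcal N\mathsf G\omega$ is a uniform contraction of the set of $L^2$ functions with mean $\bar\omega$. Its fixed point $\omega_\tau$ depends continuously on $\tau$. It equals $\bar\omega$ for $\tau=0$ and $g(\psi)$ for $\tau=1$.

The functions $\psi_\tau=\mathsf G\omega_\tau$ solve \eqref{semi} with the nonlinearities $(1-\tau)\bar\omega+\tau g(\,\cdot+c_\tau)$. These satisfy the bounds in Theorem \ref{thm3} uniformly in $\tau$. Hence the $\psi_\tau$ are bounded in $C^{2,1/2}(\bar D)$ and form a continuous path in $C^2(\bar D)$. The path starts at the simple function $\bar\omega\,\mathsf G1$ and ends at $\psi$. By Theorem \ref{thm3}, $\psi$ is simple. \qed

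\begin{thebibliography}{99}

\bibitem{A1} V. I. Arnold, Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid, \emph{Soviet Math. Dokl.} 6 (1965), 773--777.

\bibitem{A2} V. I. Arnold, On an a priori estimate in the theory of hydrodynamical stability, \emph{Amer. Math. Soc. Transl.} 79 (1969), 267--269.

\bibitem{AK} V. I. Arnold and B. A. Khesin, \emph{Topological Methods in Hydrodynamics}, Springer, 1998.

\bibitem{Bu} C. C. Burch, The Dini condition and regularity of weak solutions of elliptic equations, \emph{J. Differential Equations} 30 (1978), 308--323.

\bibitem{B87} G. R. Burton, Rearrangements of functions, maximization of convex functionals, and vortex rings, \emph{Math. Ann.} 276 (1987), 225--253.

\bibitem{B89} G. R. Burton, Variational problems on classes of rearrangements and multiple configurations for steady vortices, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 6 (1989), 295--319.

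\bibitem{B05} G. R. Burton, Global nonlinear stability for steady ideal fluid flow in bounded planar domains, \emph{Arch. Ration. Mech. Anal.} 176 (2005), 149--163.

\bibitem{CC} X. Cabr\'e and S. Chanillo, Stable solutions of semilinear elliptic problems in convex domains, \emph{Selecta Math. (N.S.)} 4 (1998), 1--10.

\bibitem{CWW} D. Cao, G. Wang and Y. Wang, Boundary regularity, finiteness and stability of energy-maximizing vortex patches, arXiv:2611.19694.

\bibitem{CS} A. Choffrut and V. \v Sver\'ak, Local structure of the set of steady-state solutions to the 2D incompressible Euler equations, \emph{Geom. Funct. Anal.} 22 (2012), 136--201.

\bibitem{CV} Y. Colin de Verdi\`ere and J. Vey, Le lemme de Morse isochore, \emph{Topology} 18 (1979), 283--293.

\bibitem{CDG} P. Constantin, T. D. Drivas and D. Ginsberg, Flexibility and rigidity in steady fluid motion, \emph{Comm. Math. Phys.} 385 (2021), 521--563.

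\bibitem{El} T. M. Elgindi, Dynamics of ideal fluid flows, arXiv:2511.16254.

\bibitem{EH} T. M. Elgindi and Y. Huang, On the flexibility of 2D Euler steady states, arXiv:2604.12962.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GK} V. L. Ginzburg and B. A. Khesin, Steady fluid flows and symplectic geometry, \emph{J. Geom. Phys.} 14 (1994), 195--210.

\bibitem{GHS} H. Grad, P. N. Hu and D. C. Stevens, Adiabatic evolution of plasma equilibrium, \emph{Proc. Natl. Acad. Sci. USA} 72 (1975), 3789--3793.

\bibitem{Gr} M. Grossi, A Morse lemma for degenerate critical points of solutions of nonlinear equations in $\mathbb R^2$, arXiv:1806.08559.

\bibitem{HN} F. Hamel and N. Nadirashvili, Shear flows of an ideal fluid and elliptic equations in unbounded domains, \emph{Comm. Pure Appl. Math.} 70 (2017), 590--608.

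\bibitem{HNS} F. Hamel, N. Nadirashvili and Y. Sire, Convexity of level sets for elliptic problems in convex domains or convex rings: two counterexamples, \emph{Amer. J. Math.} 138 (2016), 499--527.

\bibitem{IK} A. Izosimov and B. Khesin, Characterization of steady solutions to the 2D Euler equation, \emph{Int. Math. Res. Not.} (2017), 7459--7503.

\bibitem{LS} P. Laurence and E. Stredulinsky, A new approach to queer differential equations, \emph{Comm. Pure Appl. Math.} 38 (1985), 333--355.

\bibitem{Sp} R. P. Sperb, \emph{Maximum Principles and Their Applications}, Academic Press, 1981.

\bibitem{Te} R. Temam, Monotone rearrangement of a function and the Grad--Mercier equation of plasma physics, in \emph{Recent Methods in Nonlinear Analysis (Rome, 1978)}, Pitagora, Bologna, 1979.

\bibitem{WWZ} F. Wang, G. Wang and B. Zuo, On the positive constant in Arnold's second stability theorem for a bounded domain, arXiv preprint, 2025.

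\end{thebibliography}

\end{document}
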